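\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathscr H}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator*{\osc}{osc}

\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title[Kolmogorov equations in arbitrary Lipschitz domains]
{Boundary Harnack principle, kernel functions and Fatou's theorem for
Kolmogorov equations in arbitrary intrinsic Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35K65, 35H20; Secondary 35K70, 31C35, 31B25}
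\keywords{Kolmogorov equation, boundary Harnack principle, partial regularity,
kernel function, Fatou theorem.}

\begin{abstract}
We study the equation
\[
 \nabla_x\cdot(\mathsf A\nabla_xu)+x\cdot\nabla_yu-\partial_tu=0
\]
above an arbitrary intrinsic Lipschitz graph in \(\R^{2m+1}\). The matrix
\(\mathsf A\) is measurable and uniformly elliptic, and no symmetry or
smallness in the variable \(y_m\) is assumed. We prove that quotients of
positive solutions vanishing on the graph are H\"older continuous at every
boundary point outside a set of Hausdorff dimension at most \(4m-2\), that is,
of codimension three in the boundary. This bound is attained. The kernel
functions at any boundary point span a space of bounded dimension, and the
kernel function is unique outside a set of codimension three. Poisson
integrals converge to their data almost everywhere along backward cones. In
the usual non-tangential cones Fatou's theorem is false: for
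\(\mathsf A=I\), a bounded solution can fail to have a non-tangential limit at
almost every boundary point.
\end{abstract}

\maketitle

\section{Introduction}

Kolmogorov's operator
\[
 \cK=\Delta_x+Y,\qquad Y=x\cdot\nabla_y-\partial_t,\qquad
 (x,y,t)\in\R^m\times\R^m\times\R,
\]
describes a particle with position \(y\) whose velocity \(x\) is a Brownian
motion \cite{Kol}. It is hypoelliptic \cite{Hor}, and its scaling gives
\(x,y,t\) the weights \(1,3,2\). We work with its version with measurable
coefficients,
\[
 \cL=\nabla_x\cdot\bigl(\mathsf A(x,y,t)\nabla_x\bigr)+Y,
\]
in domains \(\Omega=\{x_m>\psi(x',y,t)\}\), where \(\psi\) is Lipschitz in the
geometry of the operator.

Three facts summarize the classical boundary theory in Lipschitz domains. The
quotient of two positive solutions which vanish on a piece of the boundary is
H\"older continuous there. Each boundary point is the pole of exactly one
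kernel function, up to a constant factor. Bounded solutions have
non-tangential limits almost everywhere with respect to harmonic measure. See
\cite{HW,CFMS,JK} for elliptic equations and \cite{Kem,FGS,FSY} for parabolic
ones. The modern parabolic theory rests on the backward Harnack inequality,
which bounds the value of a solution at a forward reference point by its value
at a backward one, uniformly in the scale.

For Kolmogorov operators, Cinti, Nystr\"om and Polidoro \cite{CNP} obtained
the Carleson estimate in intrinsic Lipschitz domains. Nystr\"om and Polidoro
\cite{NP} proved the backward Harnack inequality and the H\"older continuity
of quotients for \(\cK\), provided that \(\psi\) does not depend on \(y_m\).
Litsg{\aa}rd and Nystr\"om \cite{LN} treated \(\cL\) when neither \(\psi\) nor
\(\mathsf A\) depends on \(y_m\). They also showed that boundedness of
quotients requires no such hypothesis. Recently Nystr\"om \cite{N} proved
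H\"older continuity for \(\cK\) when the \(C^{0,1/3}\) seminorm of \(\psi\) in
\(y_m\) is small, and asked what happens for a general intrinsic Lipschitz
graph \cite[Remark~3.3 and Section~7]{N}.

We answer this question for each of the three classical facts, and for all
operators \(\cL\). None of them survives as stated, and each has a substitute
which holds with no additional hypothesis. The boundary of \(\Omega\) has
intrinsic dimension \(4m+1\).

\begin{itemize}
\item Quotients are H\"older continuous at every boundary point outside a set
of dimension at most \(4m-2\), which does not depend on the solutions. They
can be discontinuous on a set of exactly this dimension
(Theorems~\ref{thm:quant} and \ref{thm:dim}).
\item At every boundary point the kernel functions span a space of dimension
at most \(N\), where \(N\) is a structural constant. The dimension is one
outside a set of dimension at most \(4m-2\), and this is again sharp
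(Theorem~\ref{thm:kernel}).
\item Poisson integrals converge almost everywhere in cones around the curve
of backward reference points. In full non-tangential cones they can diverge
almost everywhere (Theorems~\ref{thm:fatou} and \ref{thm:nofatou}).
\end{itemize}

The proofs do not use a backward Harnack inequality. Instead we show that its
failure at one point has a cost at other points. Suppose that \(u\) is very
small at the backward reference point of \(\xi\). An admissible curve with a
large velocity \(x_m\) can increase \(y_m\) by a fixed amount in a very short
time. Hence \(u\) is very small in almost all of the past of any boundary point
\(\widetilde\xi\) which lies beyond \(\xi\) on the same \(y_m\)-line. It then
vanishes to a very high order at \(\widetilde\xi\). But a positive solution
has a bounded order of vanishing, so this can occur only at a small proportion
of scales. At all other scales the points of failure form essentially a graph
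over \((x',y',t)\). Since \(y_m\) has weight three, such a graph has
codimension three.

\subsection{Related work}

Adjusting the final value of \(y_m\) by raising the velocity is a device from
\cite[Lemma~5.1]{N}, where it is adapted from \cite{NP} and used in
\(y_m\)-independent domains. The local estimates of Section~\ref{sec:local}
are essentially those of \cite{CNP,NP,LN}. We need them in a slightly different
form, and give short proofs in the manner of \cite{BB,DS}. Counting points by
their sequences of good and bad scales is borrowed from quantitative
stratification \cite{CN}. Our bound on the number of kernel functions uses a
variant of the dimension count of \cite{CM,Kle}, which \cite{N} applied to
global solutions in cylindrical domains. Finite multiplicity of Martin
boundary points is known for the Laplacian in John domains \cite{AHL}.
One-sided approach regions occur in the fine limit theory of the heat equation
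\cite{Doob}, and the self-similar solutions in Section~\ref{sec:example} are of
a type familiar from integrated Brownian motion \cite{GJW}.

Kim and Weidner \cite{KW} prove boundary Harnack estimates at the grazing set
of a domain in the position variable, which is a different geometry. An
application of \cite{N} to the obstacle problem is given in \cite{N2}.

\subsection{Organization of the paper}

Sections~\ref{sec:setting} and \ref{sec:main} contain the notation and the
statements, and Section~\ref{sec:local} the local estimates. The size of the
exceptional set is estimated in Section~\ref{sec:partial}. Kernel functions
are treated in Section~\ref{sec:kernel}, sharpness in
Section~\ref{sec:example}, and Fatou's theorem in Section~\ref{sec:fatou}.
Section~\ref{sec:conclusion} lists some questions which remain open.

\section{Geometric setting}\label{sec:setting}

Let \(m\geq1\), and let \(\mathsf A\) be a measurable symmetric matrix with
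eigenvalues in \([\kappa^{-1},\kappa]\). A \emph{solution} is a continuous
function \(u\) with \(\nabla_xu\in L^2_{\rm loc}\) and \(\cL u=0\) in
distributions. Subsolutions and supersolutions are defined in the same way,
with \(\cL u\geq0\) and \(\cL u\leq0\). We use freely that the positive part
of a subsolution is a subsolution, as well as the Caccioppoli inequality and
the interior H\"older estimate with bounded right-hand side \cite{GIMV,GM}.

A constant is \emph{structural} if it depends only on \(m\), \(\kappa\) and the
Lipschitz constant \(M\) below. The letters \(c,C\) denote positive structural
constants, and subscripts indicate further dependence.

\subsection{The underlying group structure}

The class of operators \(\cL\) is preserved by the left translations and the
dilations
\[
 (\widetilde x,\widetilde y,\widetilde t)\circ(x,y,t)
 =(\widetilde x+x,\widetilde y+y-t\widetilde x,\widetilde t+t),\qquad
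 \delta_r(x,y,t)=(rx,r^3y,r^2t).
\]
For \(P=(x,y,t)\) we write \(t_P=t\) and put
\[
 \|P\|=\max\bigl\{|x|,\ |y+\tfrac12tx|^{1/3},\ |t|^{1/2}\bigr\},\qquad
 d(P,\widetilde P)=\|\widetilde P^{-1}\circ P\|.
\]
In the variable \(z=y+\frac12tx\), inversion is a change of sign, and the
middle entry of a product is
\(\widetilde z+z+\frac12(\widetilde tx-t\widetilde x)\). It follows that \(d\)
is a metric. It is equivalent to the quasi-distance of \cite{N}. Balls
\(B_r(P)\) and Hausdorff dimension refer to \(d\). We have
\(|B_r|=cr^{4m+2}\), where \(B_r=B_r(0)\).

Write \(x=(x',x_m)\) and \(y=(y',y_m)\). The map \(\pi(x,y,t)=(x',y',t)\) is a
\(1\)-Lipschitz homomorphism onto the corresponding group with \(m-1\) in place
of \(m\). Balls in that group have measure \(cr^{4m-2}\).

\subsection{Intrinsic graph domains}

For a continuous function \(\psi\), let
\[
 \rho(P)=x_m-\psi(x',y,t),\qquad \Omega=\{\rho>0\},\qquad
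 \Delta=\{\rho=0\},\qquad D_r(P)=\Omega\cap B_r(P).
\]
Put \([P]=|x'|+|y'|^{1/3}+|y_m|^{1/3}+|t|^{1/2}\). As in \cite{LN,N}, we call
\(\psi\) and \(\Omega\) \emph{intrinsic Lipschitz} with constant \(M\geq1\) if
\begin{equation}\label{eq:lip}
 |x_m|\leq M[P]\qquad\text{whenever }\xi\in\Delta\text{ and }
 \xi\circ P\in\Delta .
\end{equation}
This is assumed throughout. For all \(P_0\) and \(P=(x,y,t)\) it gives
\begin{equation}\label{eq:height}
 |\rho(P_0\circ P)-\rho(P_0)-x_m|\leq\tfrac12|\rho(P_0)|+M_1[P],
\end{equation}
with \(M_1=M_1(M)\). Indeed, write \(P_0=\xi\circ(\rho_0e_m,0,0)\) with
\(\xi\in\Delta\). Then \(P_0\circ P=\xi\circ(x+\rho_0e_m,y-t\rho_0e_m,t)\), so
the left side is at most \(M[P]+M|t\rho_0|^{1/3}\), and Young's inequality
applies. In particular \(c|\rho(P)|\leq d(P,\Delta)\leq|\rho(P)|\).

For \(P\in\overline\Omega\), let \(\sH(P,r)\) be the space of solutions in
\(D_r(P)\) which vanish continuously on \(\Delta\cap B_r(P)\).

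The map \((x,y,t)\mapsto(x,-y,-t)\) is an isometric automorphism. It preserves
\eqref{eq:lip} and turns \(\cL^*=\nabla_x\cdot(\mathsf A\nabla_x)-Y\) into an
operator of the form \(\cL\). All results therefore apply to \(\cL^*\) as well.
We mark the corresponding objects with a star.

\subsection{Reference points}

Fix \(\Lambda\geq5\) with \(M_1(1+\Lambda^{1/3})\leq\Lambda/2\). For
\(P\in\overline\Omega\), define
\[
 A_r^\pm(P)=P\circ\delta_{kr}\bigl(\Lambda e_m,\mp\tfrac23\Lambda e_m,\pm1\bigr),
 \qquad \cA_r^\pm(P)=B_{c_0kr}\bigl(A_r^\pm(P)\bigr).
\]
The structural constants \(c_0\in(0,1)\) and \(k\geq1\), and a further one
\(K\geq4\), are fixed in Lemma~\ref{lem:reference}. By \eqref{eq:height},
\begin{equation}\label{eq:clear}
 \rho(A_r^\pm(P))\geq\tfrac12\rho(P)+2kr .
\end{equation}
The non-tangential cones and the \emph{backward cone} at \(\xi\in\Delta\) are
\[
 \Gamma_b(\xi)=\{P\in\Omega:d(P,\xi)<b\rho(P)\},\qquad
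 \Gamma^-(\xi)=\bigcup_{r>0}\cA_r^-(\xi).
\]

\section{Main results}\label{sec:main}

\subsection{The boundary Harnack principle}

About \(r^{-(4m+1)}\) balls of radius \(r\) are needed to cover a unit piece of
\(\Delta\). Our first theorem gives the H\"older estimate for quotients on all
but a fraction \(r^{3-\eta}\) of them.

\begin{theorem}\label{thm:quant}
Let \(\eta\in(0,1)\) and \(H\geq1\). There are
\(\sigma=\sigma(m,\kappa,M,\eta)>0\) and \(C_{\eta,H}\) with the following
property. Let \(\xi_0\in\Delta\), and let \(u\in\sH(\xi_0,K)\) be non-negative,
with
\[
 0<\sup_{D_2(\xi_0)}u\leq Hu(A_1^-(\xi_0)).
\]
For each \(r\in(0,1/2)\) there is a set \(E_r\), the union of at most
\(C_{\eta,H}\,r^{-(4m-2)-\eta}\) balls of radius \(r\), such that
\[
 \osc_{D_r(\xi)}\frac vu\leq C_{\eta,H}\,r^\sigma\,
 \frac{\sup_{D_2(\xi_0)}|v|}{u(A_1^-(\xi_0))}
\]
for every \(\xi\in(\Delta\cap B_{1/2}(\xi_0))\setminus E_r\) and every
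\(v\in\sH(\xi_0,2)\).
\end{theorem}

Let \(\sH_\xi\) be the space of germs at \(\xi\in\Delta\) of functions in
\(\bigcup_r\sH(\xi,r)\). We shall see that it contains a positive element
\(h\), and that any two positive elements are comparable near \(\xi\). Thus
\[
 \sH_\xi^0=\{v\in\sH_\xi:\ v(P)/h(P)\to0\text{ as }P\to\xi\},\qquad
 n(\xi)=\dim\bigl(\sH_\xi/\sH_\xi^0\bigr)
\]
do not depend on \(h\). All quotients have a limit at \(\xi\) exactly when
\(n(\xi)=1\). We call \(\xi\) a \emph{H\"older point} if there is
\(\sigma>0\) such that
\[
 \osc_{D_r(\xi)}\frac vu=O(r^\sigma)\quad\text{as }r\to0,
 \qquad\text{for all }u,v\in\sH_\xi\text{ with }u>0 .
\]
Let \(\Sigma\) be the set of the remaining boundary points. It depends only on
\(\cL\) and \(\Omega\).

\begin{theorem}\label{thm:dim}
For every operator \(\cL\) and every intrinsic Lipschitz domain:
\begin{enumerate}
\item[(i)] \(\dim\Sigma\leq4m-2\);
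\item[(ii)] \(1\leq n(\xi)\leq N\) for all \(\xi\in\Delta\), where \(N\) is
structural.
\end{enumerate}
For every \(m\) there is an intrinsic Lipschitz domain in which a quotient of
two positive solutions of \(\cK u=0\), both vanishing on an open part of
\(\Delta\), has no limit on a subset of that part of dimension \(4m-2\).
\end{theorem}

\subsection{Kernel functions}

A \emph{kernel function} at \(\xi\in\Delta\) is a non-negative solution in
\(\Omega\) which vanishes continuously on \(\Delta\setminus\{\xi\}\) and is
bounded outside every neighborhood of \(\xi\). Let \(\omega^P\) be the
Kolmogorov measure with pole at \(P\), recalled in
Section~\ref{sub:dirichlet}. ``Almost everywhere'' means outside a set which is
\(\omega^P\)-null for every \(P\in\Omega\).

\begin{theorem}\label{thm:kernel}
The kernel functions at \(\xi\) span a space of dimension exactly
\(n^*(\xi)\). In particular this dimension lies between \(1\) and \(N\). It
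equals one outside a set of dimension at most \(4m-2\), and hence almost
everywhere. The bound \(4m-2\) is attained for \(\cK\).
\end{theorem}

\subsection{Fatou's theorem}

For a bounded Borel function \(f\) on \(\Delta\), let
\(u_f(P)=\int f\dd\omega^P\).

\begin{theorem}\label{thm:fatou}
For every \(\cL\), every intrinsic Lipschitz domain and every bounded Borel
function \(f\), we have \(u_f(P)\to f(\xi)\) as \(P\to\xi\) in
\(\Gamma^-(\xi)\), for almost every \(\xi\).
\end{theorem}

\begin{theorem}\label{thm:nofatou}
Let \(\cL=\cK\) and \(m\geq1\). There are an intrinsic Lipschitz domain, a
number \(b\), and a Borel function \(f\) with \(|f|\leq1\) such that, for
almost every \(\xi\),
\[
 \liminf_{\Gamma_b(\xi)\ni P\to\xi}u_f(P)\leq-\frac12,\qquad
 \limsup_{\Gamma_b(\xi)\ni P\to\xi}u_f(P)\geq\frac12 .
\]
\end{theorem}

\section{Local estimates}\label{sec:local}

\subsection{Harnack chains and boundary decay}

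We use the Harnack and weak Harnack inequalities of \cite{GIMV,GI}, in the
following form, which is contained in \cite[Theorem~5]{GM}. There are
\(R_0,\varepsilon_0,p,C>0\), depending only on \(m\) and \(\kappa\), such that,
with \(V_s(P)=B_{\varepsilon_0s}(P\circ(0,0,-s^2))\),
\begin{equation}\label{eq:harnack}
 \Bigl(\frac1{|V_s(P)|}\int_{V_s(P)}u^p\Bigr)^{1/p}\leq Cu(P)
\end{equation}
for every non-negative supersolution in \(B_{R_0s}(P)\cap\{t\leq t_P\}\). For
solutions, the left side can be replaced by \(\sup_{V_s(P)}u\).

An \emph{\(L\)-path} is a curve \(\gamma(\tau)=(x(\tau),y(\tau),t_0-\tau)\),
\(0\leq\tau\leq T\), with \(\dot y=x\), \(|\dot x|\leq L\) and
\(1/L\leq T\leq L\). Any point is joined to any point with a smaller time
coordinate by a path on which \(x\) is a quadratic polynomial.

\begin{lemma}\label{lem:chain}
Let \(U\) be the \(1/L\)-neighborhood of an \(L\)-path \(\gamma\). If
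\(P\in B_{c_L}(\gamma(0))\) and \(u\) is a non-negative solution in
\(U\cap\{t\leq t_P\}\), then
\[
 \sup_{B_{c_L}(\gamma(T))}u\leq C_Lu(P).
\]
The same holds for supersolutions, with the \(L^p\) mean in place of the
supremum.
\end{lemma}

\begin{proof}
We have
\(\delta_{1/s}(\gamma(\tau)^{-1}\circ\gamma(\tau+s^2))=(O(Ls),O(Ls),-1)\). For
small \(\varepsilon\) and small \(s\), depending on \(L\), it follows that
\(B_{\varepsilon s}(\gamma(\tau+s^2))\subset V_s(Z)\) for all
\(Z\in B_{\varepsilon s}(\gamma(\tau))\). Choose \(s\) so that \(T/s^2\) is an
integer, and iterate \eqref{eq:harnack}.
\end{proof}

Suppose that \(w\) is a subsolution in \(\Omega\cap U\), with \(U\) open, which
is continuous up to \(\Delta\cap U\) and non-positive there. Then \(w^+\),
extended by zero, is a subsolution in \(U\). This is clear for
\((w-\varepsilon)^+\), and the Caccioppoli inequality allows
\(\varepsilon\to0\). Functions which vanish on \(\Delta\) will always be
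extended by zero.

\begin{lemma}\label{lem:decay}
Let \(P\in\Omega\). Let \(w\leq1\) be a subsolution in
\(D_r(P)\cap\{t\leq t_P\}\), continuous up to \(\Delta\) and non-positive there.
\begin{enumerate}
\item[(i)] \(w(P)\leq C(\rho(P)/r)^\alpha\), where \(\alpha>0\) is structural.
\item[(ii)] If also \(w\leq0\) for \(t\leq t_P-s^2\), then
\(w(P)\leq Ce^{-cr/s}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Replace \(w\) by \(w^+\), and write \(B_s^-(Z)=B_s(Z)\cap\{t\leq t_Z\}\). If
\(0<\rho(Z)\leq s\), then by \eqref{eq:height} the path
\[
 Z\circ\delta_s\bigl(-\Lambda\tau e_m,-\tfrac12\Lambda\tau^2e_m,-\tau\bigr),
 \qquad0\leq\tau\leq1,
\]
ends at a point with \(\rho\leq-s\). So \(w\) vanishes on a ball of radius
\(cs\) about its endpoint. Lemma~\ref{lem:chain}, applied to \(\sup w-w\),
gives
\begin{equation}\label{eq:step}
 w(Z)\leq(1-c)\sup_{B^-_{Cs}(Z)}w
 \qquad\text{if }B^-_{Cs}(Z)\subset B_r^-(P).
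\end{equation}
For \(s\geq\rho(P)\) we have \(\rho\leq Cs\) on \(B_s(P)\). Hence
\(\sup_{B_s^-(P)}w\leq(1-c)\sup_{B^-_{Cs}(P)}w\) as long as \(Cs\leq r\), and
(i) follows. In case (ii), the path \(Z\circ(0,0,-\tau s^2)\),
\(0\leq\tau\leq2\), gives \eqref{eq:step} with no condition on \(\rho(Z)\). We
iterate it about \(r/(Cs)\) times.
\end{proof}

Letting \(r\to\infty\) in (i) gives the maximum principle for bounded
subsolutions in \(\Omega\cap\{t\leq t_0\}\). Together with the interior
H\"older estimate, (i) also shows that the functions in \(\sH(P,2)\) which are
bounded by one have a structural modulus of continuity on \(B_1(P)\).

\subsection{Comparison with reference points}

\begin{lemma}\label{lem:reference}
There are structural constants \(c_0,k,K,\nu\) such that
\(\cA^\pm_{2r}(P)\subset D_{Kr}(P)\) and the following holds. Let
\(P\in\overline\Omega\), and let \(u\geq0\) be a solution in \(D_{Kr}(P)\). Then
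\begin{equation}\label{eq:balls}
 \sup_{\cA_r^+(P)}u\leq C\inf_{\cA_{2r}^+(P)}u,\qquad
 \sup_{\cA_{2r}^-(P)}u\leq C\inf_{\cA_r^-(P)}u .
\end{equation}
For \(Z\in D_{2r}(P)\) and \(\varrho=\min\{\rho(Z),r\}\),
\begin{equation}\label{eq:power}
 c(\varrho/r)^\nu u(A_r^-(P))\leq u(Z)\leq C(r/\varrho)^\nu u(A_r^+(P)).
\end{equation}
The equation is needed only in \(\{\rho>cr\}\) for \eqref{eq:balls}, and only in
\(\{\rho>c\varrho\}\) for \eqref{eq:power}. The lower bound in \eqref{eq:power}
holds for supersolutions if \(u(A_r^-(P))\) is replaced by the \(L^p\) mean over
\(\cA_r^-(P)\).
\end{lemma}

\begin{proof}
Parametrized by decreasing time, the arcs \(\{A_s^\pm(P):r\leq s\leq2r\}\) are
translates of two fixed paths dilated by \(kr\). By \eqref{eq:clear} and
Lemma~\ref{lem:chain} we get \eqref{eq:balls}, with \(c_0\) independent of
\(k\). By continuity of the group law and scaling, we can take \(k\) so large
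that \(d(A_{r/2}^\pm(Z),A_{r/2}^\pm(P))<c_0kr/4\) whenever \(d(Z,P)<2r\).

Choose \(s=2^{-i}r\), \(i\geq1\), comparable to a small structural multiple of
\(\varrho\). The quadratic paths from \(A_s^+(Z)\) to \(Z\) and from \(Z\) to
\(A_s^-(Z)\) stay in \(B_{Cs}(Z)\subset\{\rho>c\varrho\}\). Thus
\(cu(A_s^-(Z))\leq u(Z)\leq Cu(A_s^+(Z))\). Now apply \eqref{eq:balls} \(i-1\)
times with center \(Z\), and once with center \(P\). This gives
\eqref{eq:power} if \(K\) is large. For supersolutions use the last assertion of
Lemma~\ref{lem:chain} at each step.
\end{proof}

\begin{lemma}\label{lem:compare}
Let \(P\in\overline\Omega\), let \(u\in\sH(P,Kr)\) be non-negative, and let
\(v\in\sH(P,2r)\) be bounded. Then, in \(D_r(P)\),
\begin{align}
 u&\leq Cu(A_r^+(P)),\label{eq:carleson}\\
 u(A_r^-(P))\,|v|&\leq C\Bigl(\sup_{D_{2r}(P)}|v|\Bigr)u .\label{eq:weak}
\end{align}
\end{lemma}

\begin{proof}
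Let \(P=0\) and \(r=1\). We may assume that \(u\not\equiv0\) in \(D_2\). Let
\(Z\) maximize \((2-\|Z\|)^\nu u(Z)\) over \(D_2\), and put \(s=2-\|Z\|\). Then
\(u\leq2^\nu u(Z)\) on \(D_{s/2}(Z)\), so Lemma~\ref{lem:decay}(i) forces
\(\rho(Z)\geq cs\). By \eqref{eq:power}, \(s^\nu u(Z)\leq Cu(A_1^+(0))\). This
proves \eqref{eq:carleson}.

For \eqref{eq:weak} we may normalize, by \eqref{eq:power}, so that
\(u\geq\min\{\rho,1\}^\nu\) and \(|v|\leq1\) in \(D_2\). Put
\[
 r_j=1+2^{-j},\qquad s_j=\varepsilon2^{-j},\qquad
 b_0=0,\qquad b_{j+1}=b_j+4^{-\nu j}s_j^{-\nu}.
\]
We claim that \(v-b_ju\leq4^{-\nu j}\) in \(D_{r_j}\). This holds for \(j=0\).
If it holds for \(j\), then \(w=v-b_{j+1}u\) is at most \(4^{-\nu j}\) in
\(D_{r_j}\), and is non-positive where \(\rho\geq s_j\). At the other points of
\(D_{r_{j+1}}\), Lemma~\ref{lem:decay}(i) with radius \(2^{-j-1}\) gives
\(w\leq C\varepsilon^\alpha4^{-\nu j}\). A small structural \(\varepsilon\)
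closes the induction. The sequence \(b_j\) is bounded, so \(v\leq Cu\) in
\(D_1\). The same applies to \(-v\).
\end{proof}

\begin{lemma}\label{lem:osc}
Let \(u,v\in\sH(\xi,Kr)\), with \(u>0\) and \(v/u\) bounded. If
\(0<\beta\leq1\) and \(u(A_r^-(\xi))\geq\beta\sup_{D_{2r}(\xi)}u\), then
\[
 \osc_{D_r(\xi)}\frac vu\leq(1-c\beta)\osc_{D_{Kr}(\xi)}\frac vu .
\]
\end{lemma}

\begin{proof}
We may assume that \(v/u\) has infimum \(0\) and supremum \(1\) in
\(D_{Kr}(\xi)\). One of the non-negative solutions \(w=v\) and \(w=u-v\) is at
least \(u/2\) at \(A_r^-(\xi)\). By \eqref{eq:weak} for the pair \((w,u)\), we
have \(w\geq c\beta u\) in \(D_r(\xi)\).
\end{proof}

\subsection{The Dirichlet problem}\label{sub:dirichlet}

Call \(\mathsf A\) \emph{smooth} if it is \(C^\infty\) and equals the identity
outside a compact set. For such \(\mathsf A\) and compactly supported
continuous data \(f\), the Dirichlet problem has a solution in
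\(C(\overline\Omega)\), given by \(\int f\dd\omega^P\) for probability measures
\(\omega^P\) \cite[Theorem~3.1]{LN}. In general, take smooth
\(\mathsf A_j\to\mathsf A\) almost everywhere and cut off the data. The
interior estimates and Lemma~\ref{lem:decay}(i) give a bounded solution for all
bounded continuous data, and it is unique by the maximum principle. This
defines probability measures \(\omega^P\), and \(\omega_j^P\to\omega^P\) weakly.
By a monotone class argument, \(u_f\) is a solution for every bounded Borel
function \(f\).

Given \(\xi\in\Delta\) and \(R>0\), take a continuous \(f\geq0\) which vanishes on
\(B_R(\xi)\) and equals one outside \(B_{2R}(\xi)\). Then \(h=u_f\) equals one
for \(t<t_\xi-4R^2\). By \eqref{eq:power} with large \(r\), \(h\) is a positive
element of \(\sH(\xi,R)\). Any two positive germs are comparable by
\eqref{eq:weak}.

For \(f\in C_c^\infty(\Omega)\), the \emph{Green potential} \(Gf\) is the bounded
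function in \(C(\overline\Omega)\) with \(\cL Gf=-f\) in \(\Omega\) and \(Gf=0\) on
\(\Delta\). To obtain it, solve \(\cL_jV_j=-f\) in \(\R^{2m+1}\) with the
fundamental solution. Then \(|V_j|\leq T\sup|f|\) if \(f\) is supported in a time
interval of length \(T\). Pass to a limit \(V\), and subtract the solution with
boundary data \(V\). By the maximum principle, \(Gf\geq0\) if \(f\geq0\), and
\(Gf=0\) at times before the support of \(f\).

Finally, for \(\xi\in\Delta\) and small \(r\),
\begin{equation}\label{eq:null}
 \omega^P(B_r(\xi))\leq C_Pr^{4m}.
\end{equation}
It suffices to prove this for smooth \(\mathsf A\). By \cite{LPP}, the
fundamental solution is bounded above and below by multiples of fundamental
solutions with constant coefficients, with constants depending only on \(m\)
and \(\kappa\). With pole at \(Z=\xi\circ(0,0,-5r^2)\), it is thus at least
\(cr^{-4m}\) on \(B_{2r}(\xi)\), and at most \(Cd(P,Z)^{-4m}\) at \(P\). The maximum
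principle gives \eqref{eq:null}.

\section{The size of the exceptional set}\label{sec:partial}

\subsection{Fast paths in the direction \texorpdfstring{\(y_m\)}{y m}}

In the next lemma the path is allowed to go far from its endpoints. This does
no harm, because only the sign of \(u\) is used along it.

\begin{lemma}\label{lem:fast}
Let \(K_1=2k^2+1\). There is a structural \(b_*>0\) with the following property.
Let \(\xi\in\Delta\), \(0<R\leq\ell s\) and \(P\in\overline\Omega\), and suppose
that \(\xi^{-1}\circ P=(x,y,t)\) satisfies
\[
 |x|\leq7MR,\qquad |y'|\leq b_*R^3,\qquad \tfrac12R^3\leq y_m\leq2R^3,\qquad
 K_1s^2\leq-t\leq b_*R^2 .
\]
Then \(u(A_s^+(P))\leq C_\ell\,u(A_s^-(\xi))\) for every non-negative solution
\(u\) in \(D_{C_\ell s}(\xi)\).
\end{lemma}

\begin{proof}
Let \(\xi=0\) and \(R=1\), so that \(s\geq1/\ell\) and \(k^2s^2\leq b_*\). The
constants \(C\) in this proof do not depend on \(b_*\). Put \(Z_0=A_s^-(0)\),
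\(Z_1=A_s^+(P)\), \(Z_i=(x^i,y^i,t_i)\) and \(T=t_0-t_1\). For small \(b_*\),
\[
 s^2\leq T\leq b_*,\qquad |x^i|\leq C,\qquad |y^0|+|y^1-y|\leq Cb_*,\qquad
 \tfrac14\leq y_m^1-y_m^0\leq3 .
\]
Also \(\rho(Z_i)\geq s\). We construct a path \(\gamma\) from \(Z_0\) to \(Z_1\).

Let \(x'(\tau)\) be the quadratic polynomial which gives \(x'\) and \(y'\) the
required endpoint values. Then \(|x'|\leq Cb_*/T\), \(|y'|\leq Cb_*\) and
\(|\dot x'|\leq C_\ell\). By \eqref{eq:height} there is \(h_0=Cb_*/T\), with
\(h_0\geq|x^0|+|x^1|\), such that \(\rho\geq1\) at every point with these values
of \((x',y',t)\), with \(|y_m|\leq4\) and with \(x_m\geq h_0\). Set
\[
 x_m(\tau)=\min\bigl\{h,\ x_m^0+L\tau,\ x_m^1+L(T-\tau)\bigr\},\qquad h\geq h_0,
\]
where \(L\) is large depending on \(\ell\). The endpoint values are \(x_m^0\) and
\(x_m^1\). The integral of \(x_m\) is at most \(Cb_*<1/4\) when \(h=h_0\), and at
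least \(LT^2/4-CT>3\) when \(h\) is large. We choose \(h\) so that it equals
\(y_m^1-y_m^0\). The resulting path ends at \(Z_1\). Since \(x_m\geq-C\) and
\(T\leq b_*\), we have \(|y_m|\leq4\) along it.

Where \(x_m=h\), we have \(\rho\geq1\). On the ascending part,
\(Z_0^{-1}\circ\gamma(\tau)\) has \(x_m\)-component \(L\tau\), and Young's
inequality gives
\[
 M_1[Z_0^{-1}\circ\gamma(\tau)]\leq C_\ell\tau^{1/2}+M_1(L\tau^2)^{1/3}
 \leq L\tau+C_\ell/L,
\]
with \(C_\ell\) independent of \(L\). By \eqref{eq:height},
\(\rho(\gamma(\tau))\geq s/2-C_\ell/L\geq s/4\) for large \(L\). The descending
part is treated in the same way, with base point \(Z_1\). So \(\gamma\) is a
\(C_\ell\)-path in \(B_{C_\ell}\cap\{\rho\geq1/(4\ell)\}\), and
Lemma~\ref{lem:chain} applies.
\end{proof}

\begin{lemma}\label{lem:shadow}
There is a structural \(\ell_0\) with the following property. Let
\(\xi,\widetilde\xi\in\Delta\) and \(R=d(\xi,\widetilde\xi)\), and suppose that
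\[
 d(\pi\xi,\pi\widetilde\xi)\leq2s,\qquad \ell_0s\leq R\leq\ell s .
\]
Then, after interchanging the two points if necessary, every non-negative
\(u\in\sH(\xi,C_\ell s)\) satisfies
\[
 \sup_{D_{2s}(\widetilde\xi)}u\leq C_\ell\,u(A_s^-(\xi))
 +Ce^{-cR/s}\sup_{D_R(\widetilde\xi)}u .
\]
\end{lemma}

\begin{proof}
Write \(\xi^{-1}\circ\widetilde\xi=(x,y,t)\). Then
\(|x'|+|y'|^{1/3}+|t|^{1/2}\leq Cs\), and \(|x_m|\leq M(Cs+|y_m|^{1/3})\). For
large \(\ell_0\) it follows that \(|y_m|\asymp R^3\). Interchanging the points
replaces \(y_m\) by \(-y_m-tx_m\), and \(|tx_m|\leq4s^2R\). So we may assume that
\(y_m>0\).

If \(\ell_0\) is large and \(c_1\) is a small structural constant, every
\(P\in D_{c_1R}(\widetilde\xi)\) with \(t_P\leq t_\xi-K_1s^2\) satisfies the
hypotheses of Lemma~\ref{lem:fast}, with \(y_m^{1/3}\) in place of \(R\). For
such \(P\), by \eqref{eq:carleson},
\[
 u(P)\leq Cu(A_s^+(P))\leq C_\ell\,u(A_s^-(\xi)).
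\]
Points of \(D_{2s}(\widetilde\xi)\) have time coordinate at most \(t_\xi+8s^2\).
At each of them, apply Lemma~\ref{lem:decay}(ii) to
\(u-C_\ell u(A_s^-(\xi))\), with radius \(c_1R/2\).
\end{proof}

\subsection{Counting at one scale}

For a non-negative solution \(u\), put \(S(\xi,r)=\sup_{D_{2r}(\xi)}u\). Let
\(\eta,\varepsilon,\beta\in(0,1)\). Given \(\xi_*\in\Delta\) and \(r>0\), we call
a point \(\xi\in\Delta\cap B_{r/2}(\xi_*)\)
\begin{itemize}
\item \emph{balanced} if \(u(A^-_{\varepsilon r}(\xi))\geq\beta S(\xi_*,r)\);
\item \emph{depleted} if
\(S(\xi,\varepsilon r)\leq\varepsilon^{2\nu/\eta}S(\xi_*,r)\);
\item \emph{critical} if it is neither.
\end{itemize}

\begin{proposition}\label{prop:count}
For every \(\eta\) and all \(\varepsilon\leq c_\eta\) there are
\(\beta=\beta_{\eta,\varepsilon}\) and \(K_\varepsilon\geq K\) such that the
following holds. If \(u\in\sH(\xi_*,K_\varepsilon r)\) is non-negative, then every
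\((\varepsilon r/2)\)-separated set of critical points has at most
\(\varepsilon^{-(4m-2)-\eta}\) elements.
\end{proposition}

\begin{proof}
Put \(s=\varepsilon r\) and \(\eta'=\eta/(4m+3)\). Cover \(\pi(B_{r/2}(\xi_*))\) by
\(C\varepsilon^{-(4m-2)}\) balls of radius \(s\). Suppose that two critical points
project into the same ball and are at distance
\(R\geq\varepsilon^{-\eta'}s\). Apply Lemma~\ref{lem:shadow} with
\(\ell=1/\varepsilon\). Since \(R<r\) and neither point is balanced, one of them
satisfies
\[
 S(\widetilde\xi,s)\leq
 \bigl(C_{1/\varepsilon}\,\beta+C\exp(-c\varepsilon^{-\eta'})\bigr)S(\xi_*,r).
\]
If first \(\varepsilon\) and then \(\beta\) is small, this point is depleted, which
is a contradiction.

The critical points over one ball therefore form a set of diameter at most
\(\varepsilon^{-\eta'}s\). By volume, it contains at most
\(C\varepsilon^{-(4m+2)\eta'}\) points which are \((s/2)\)-separated. We sum over
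the balls and use \(C\leq\varepsilon^{-\eta'}\).
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We obtain the exponent \(4m-2+(8m+8)\eta\), which suffices since \(\eta\) is
arbitrary. Normalize \(u(A_1^-(\xi_0))=1\). By \eqref{eq:power},
\(u\geq c\min\{\rho,1\}^\nu\) in \(D_2(\xi_0)\). Fix a small \(\varepsilon\) for which
Proposition~\ref{prop:count} applies, with \(K\varepsilon\leq1/2\) and
\(\varepsilon^{-\eta}\geq2\). Put \(r_n=\varepsilon^n/(2K_\varepsilon)\).

Let \(\cN_n\) be a maximal \((r_n/2)\)-separated subset of
\(\Delta\cap B_{1/2}(\xi_0)\). For \(n\geq1\), give each point of \(\cN_n\) a parent
in \(\cN_{n-1}\) at distance less than \(r_{n-1}/2\). A point \(\zeta_n\in\cN_n\)
then has ancestors \(\zeta_j\in\cN_j\), and
\begin{equation}\label{eq:nested}
 B_{Kr_j}(\zeta_j)\subset B_{r_{j-1}}(\zeta_{j-1}),\qquad1\leq j\leq n .
\end{equation}
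Call step \(j\) balanced, depleted or critical if \(\zeta_j\) has that property
with respect to \((\zeta_{j-1},r_{j-1})\).

The numbers \(S(\zeta_j,r_j)\) do not increase with \(j\). If \(i\) steps are
depleted, then
\[
 cr_n^\nu\leq S(\zeta_n,r_n)\leq H\varepsilon^{2\nu i/\eta}.
\]
Hence \(i\leq\eta n\) for all \(n\geq n_0\), where \(n_0\) depends only on \(\eta\),
\(H\) and the structure.

Call \(\zeta_n\) \emph{bad} if fewer than \(\eta n\) of its steps are balanced. For
\(n\geq n_0\), a bad point has at most \(2\eta n\) steps which are not critical.
There are at most \(2^n\) possible sets of such steps. Each point has at most
\(C\varepsilon^{-(4m+2)}\leq\varepsilon^{-(4m+3)}\) children, and at most
\(\varepsilon^{-(4m-2)-\eta}\) critical ones. The number of bad points in
\(\cN_n\) is thus at most
\[
 \#\cN_0\cdot2^n\,\varepsilon^{-(4m-2+\eta)n}\,\varepsilon^{-2(4m+3)\eta n}
 \leq C_\eta\,r_n^{-(4m-2)-(8m+8)\eta}.
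\]

Let \(r_{n+1}/2<r\leq r_n/2\) with \(n\geq n_0\). We obtain \(E_r\) by covering
each ball \(B_{r_n/2}(\zeta_n)\), with \(\zeta_n\) bad, by \(C_\eta\) balls of radius
\(r\). A point \(\xi\in(\Delta\cap B_{1/2}(\xi_0))\setminus E_r\) lies within
\(r_n/2\) of some \(\zeta_n\) which is not bad. By \eqref{eq:nested},
\(D_r(\xi)\subset D_{r_j}(\zeta_j)\subset D_{2r_j}(\xi)\) for all \(j\leq n\).
Lemma~\ref{lem:osc} applies at each balanced step, and gives
\begin{equation}\label{eq:iterated}
 \osc_{D_r(\xi)}\frac vu\leq(1-c\beta)^{\eta n-j}
 \osc_{D_{2r_j}(\xi)}\frac vu,\qquad 0\leq j\leq n,\quad v\in\sH(\xi,2r_j).
\end{equation}
Take \(j=0\), define \(\sigma\) by \(\varepsilon^\sigma=(1-c\beta)^\eta\), and bound
\(v/u\) in \(D_1(\xi_0)\) by \eqref{eq:weak}. For \(r>r_{n_0}/2\), \eqref{eq:weak}
alone gives the result, with \(E_r=\varnothing\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(i)]
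Apply Theorem~\ref{thm:quant} to a positive \(h\in\sH(\xi_0,K)\). The set
\(\limsup_iE_{2^{-i}}\) has dimension at most \(4m-2+\eta\). Let
\(\xi\in\Delta\cap B_{1/2}(\xi_0)\) lie outside it, and let \(v\in\sH_\xi\). By
\eqref{eq:weak}, \(v/h\) is bounded near \(\xi\). So \eqref{eq:iterated}, with a
fixed large \(j\), gives \(\osc_{D_r(\xi)}v/h=O(r^\sigma)\). If \(u\in\sH_\xi\) is
positive, then \(u/h\) is bounded below near \(\xi\), and the same estimate holds
for \(v/u=(v/h)/(u/h)\). Thus \(\xi\) is a H\"older point. Let \(\eta\to0\), and
cover \(\Delta\) by countably many balls of radius \(1/2\).
\end{proof}

\section{Finite dimensionality and kernel functions}\label{sec:kernel}

\subsection{The number of boundary profiles}

\begin{proof}[Proof of Theorem~\ref{thm:dim}\,(ii)]
Let \(h\in\sH_\xi\) be positive. It does not belong to \(\sH_\xi^0\), so
\(n(\xi)\geq1\). Let \(V\subset\sH_\xi\) be a subspace of finite dimension \(q\)
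with \(V\cap\sH^0_\xi=\{0\}\), represented on a common ball. Then
\(|v|_*=\limsup_{P\to\xi}|v(P)|/h(P)\) is a norm on \(V\). By \eqref{eq:weak} and
\eqref{eq:power}, for small \(r\),
\[
 |v|_*\leq\frac{C\sup_{D_r(\xi)}|v|}{h(A^-_{r/2}(\xi))}
 \leq C_hr^{-\nu}\sup_{D_r(\xi)}|v| .
\]
The convex bodies \(U_r=\{v\in V:\sup_{D_r(\xi)}|v|\leq1\}\) therefore have volume
\(0<|U_r|\leq C_{V,h}r^{-\nu q}\). It follows that
\(|U_{r/2}|\leq2^{(\nu+1)q}|U_r|\) for some small \(r\).

By the equicontinuity noted after Lemma~\ref{lem:decay}, \(U_r\) is covered by a
structural number \(N_0\) of translates of \(2^{-\nu-2}U_{r/2}\). Comparing volumes
gives \(1\leq N_02^{-q}\). Hence \(n(\xi)\leq\log_2N_0\).
\end{proof}

\subsection{Green's identity}

For \(\chi\in C_c^\infty\), put
\[
 \cB_\chi(w,v)=\int(v\mathsf A\nabla_xw-w\mathsf A\nabla_xv)\cdot\nabla_x\chi
 +\int vw\,Y\chi .
\]

\begin{lemma}\label{lem:green}
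Let \(w,v\) be continuous in an open set \(U\), with
\(\nabla_xw,\nabla_xv\in L^2_{\rm loc}(U)\). If \(\cL w\) and \(\cL^*v\) are Radon
measures, then for \(\chi\in C_c^\infty(U)\),
\[
 \cB_\chi(w,v)=\int\chi w\dd(\cL^*v)-\int\chi v\dd(\cL w).
\]
\end{lemma}

\begin{proof}
Let \(Jw(P)=\int\phi(Z)w(Z\circ P)\dd Z\), where \(\phi\) runs through an
approximate identity with \(\phi(Z^{-1})=\phi(Z)\). The operator \(J\) is symmetric
and commutes with \(\nabla_x\) and \(Y\). Test \(\cL^*v\) with \(J(\chi w)\), test
\(\cL w\) with \(\chi Jv\), and subtract. Since
\(\int v\,YJ(\chi w)=-\int\chi w\,YJv\), the transport terms add up to
\(\int w(Jv)Y\chi\). Every remaining term converges as \(J\) tends to the identity.
\end{proof}

A solution \(w\) which vanishes continuously on \(\Delta\) is the difference of the
subsolutions \(w^+\) and \(w^-\). So \(\cL w\) is a measure carried by \(\Delta\). It
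does not contribute in Lemma~\ref{lem:green} if \(v\) also vanishes on \(\Delta\).

\subsection{Proof of Theorem~\ref{thm:kernel}}

Let \(W\) be a kernel function at \(\xi\), and let \(v\in\sH^*_\xi\). Define
\(\langle W,v\rangle=\cB_\chi(W,v)\), where \(\chi\) has small support and equals
one near \(\xi\). By Lemma~\ref{lem:green} this does not depend on \(\chi\). We show
that it gives a non-degenerate pairing between the span of the kernel functions
and \(\sH_\xi^*/\sH_\xi^{*0}\). Fix a positive \(g\in\sH_\xi^*\).

\smallskip
\emph{Step 1: the pairing vanishes on \(\sH_\xi^{*0}\).} Let \(h\in\sH_\xi\) be
positive, and let \(r\) be so small that \(\chi=1\) near \(\overline{B_r(\xi)}\). By
\eqref{eq:weak} and compactness, there is a number \(\mu\) with \(W\leq\mu h\) in a
neighborhood of \(\partial B_r(\xi)\). Define
\[
 W_r=\mu h-(\mu h-W)^+\quad\text{in }B_r(\xi),\qquad W_r=W\quad\text{elsewhere}.
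\]
This function is continuous and vanishes on all of \(\Delta\). Moreover \(\cL W_r\)
is a measure, and it is non-positive in \(\Omega\). If \(v\geq0\) and \(\chi\geq0\),
Lemma~\ref{lem:green} gives \(\langle W,v\rangle=\cB_\chi(W_r,v)\geq0\). For
\(v\in\sH_\xi^{*0}\), apply this to the germs \(\varepsilon g\pm v\) and let
\(\varepsilon\to0\).

\smallskip
\emph{Step 2: for \(f,f_0\in C_c^\infty(\Omega)\),}
\begin{equation}\label{eq:reproduce}
 \langle W,G^*f_0\rangle=\int Wf_0,\qquad \int f\,G^*f_0=\int f_0\,Gf .
\end{equation}
Let \(\chi_R\) be a fixed cutoff, equal to one near \(\xi\), dilated about \(\xi\) by
a large factor \(R\). Lemma~\ref{lem:green} with the cutoff \(\chi_R-\chi\) gives
\[
 \cB_{\chi_R}(W,G^*f_0)-\langle W,G^*f_0\rangle=-\int Wf_0 .
\]
By the maximum principle, \(W=0\) for \(t<t_\xi\), and \(G^*f_0=0\) for large \(t\). So
the integrand of the first term is supported in a fixed time slab. In any such
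slab \(W\) decays exponentially in \(d(\cdot,\xi)\), by Lemma~\ref{lem:decay}(ii). By
the Caccioppoli inequality on unit balls, the first term tends to zero as
\(R\to\infty\). The second identity is proved in the same way, with the cutoff
\(\chi_R\).

In particular, a linear combination of kernel functions which pairs to zero with
all of \(\sH^*_\xi\) is zero.

\smallskip
\emph{Step 3: if \(v\notin\sH_\xi^{*0}\), then \(\langle W,v\rangle\neq0\) for some
kernel function \(W\).} The bounded function \(v/g\) tends to some \(l\neq0\) along a
sequence converging to \(\xi\). So there are non-negative
\(f_j\in C_c^\infty(D_{1/j}(\xi))\) with
\[
 \int f_jg=1,\qquad \int f_jv\to l .
\]
Put \(w_j=Gf_j\). Take \(f_0\geq0\) with integral one and support in
\(\cA_2^+(\xi)\). Near \(\xi\) we have \(G^*f_0\leq C_gg\), by \eqref{eq:weak} for
\(\cL^*\). By \eqref{eq:balls} and \eqref{eq:reproduce},
\[
 w_j(A_1^+(\xi))\leq C\int w_jf_0=C\int f_jG^*f_0\leq C_g .
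\]
Let \(0<s\leq1\) and \(Z\in\Omega\cap\partial B_s(\xi)\). For large \(j\),
\eqref{eq:carleson} and \eqref{eq:power} give
\(w_j(Z)\leq Cw_j(A^+_{s/(2K)}(Z))\leq C_{s,g}\). By the maximum principle the same
bound holds in \(\Omega\setminus B_s(\xi)\). A subsequence therefore converges to a
kernel function \(W\), locally uniformly away from \(\xi\), with weak convergence of
the gradients. By Lemma~\ref{lem:green},
\[
 \langle W,v\rangle=\lim_j\cB_\chi(w_j,v)=\lim_j\int f_jv=l .
\]

\smallskip
The span of the kernel functions thus has dimension \(n^*(\xi)\).
Theorem~\ref{thm:dim} for \(\cL^*\) gives the stated bounds. By \eqref{eq:null}, a
set of dimension less than \(4m\) is \(\omega^P\)-null. Sharpness is proved in the
next section. \qed

\section{Sharpness of the dimension}\label{sec:example}

We first let \(m=1\). Suppose that a continuous function \(\phi(y,t)\) satisfies
\begin{equation}\label{eq:criterion}
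 |\phi|\leq C|y|^{1/3},\qquad |\partial_y\phi|\leq C|y|^{-2/3},\qquad
 |\phi(y,t)-\phi(y,\widetilde t)|\leq C|t-\widetilde t|^{1/2}.
\end{equation}
Then \(\phi\) is intrinsic Lipschitz. Indeed, it is \(1/3\)-H\"older continuous in
\(y\), so it suffices to bound \(|\phi(y-\tau\phi(y,t),t)-\phi(y,t)|\) by
\(C|\tau|^{1/2}\). This difference is at most \(C|\tau||y|^{-1/3}\) if
\(|\tau|\leq c|y|^{2/3}\), and at most \(C|\tau|^{1/3}|y|^{1/9}\) otherwise. Both
bounds are sufficient.

For \(y<0\) put \(z=x/|y|^{1/3}\). The function \(|y|^{\lambda/3}F(z)\) is annihilated
by \(\cK\) exactly when
\begin{equation}\label{eq:ode}
 3F''+z^2F'-\lambda zF=0 .
\end{equation}
For \(\lambda>-2\), let
\[
 F_\lambda(z)=e^{-z^3/9}I_\lambda(z),\qquad
 I_\lambda(z)=\int_0^\infty s^{\lambda+1}e^{-s^3}\operatorname{Ai}(sz)\dd s .
\]
Airy's equation and an integration by parts give
\(3I_\lambda''=z^2I_\lambda'+(\lambda+2)zI_\lambda\), so \(F_\lambda\) solves
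\eqref{eq:ode}. It is positive for \(z\geq0\). Define
\[
 w_\lambda(x,y)=|y|^{\lambda/3}F_\lambda(z)\quad\text{for }y<0,\qquad
 w_\lambda(x,y)=0\quad\text{for }y\geq0,\ x>0 .
\]
Because of the factor \(e^{-z^3/9}\), this solution is smooth across
\(\{y=0,\ x>0\}\).

For \(\lambda=1\), equation \eqref{eq:ode} gives
\((zF_1'-F_1)'=-\frac13z^2(zF_1'-F_1)\), and hence
\(3F_1''=F_1(0)ze^{-z^3/9}\). So \(F_1\) is concave on the negative axis, tends to
\(-\infty\) as \(z\to-\infty\), and has exactly one zero \(-a_1\). The function
\(\lambda\mapsto F_\lambda(-a_1)\) is real analytic and tends to \(+\infty\) as
\(\lambda\downarrow-2\). We can therefore fix \(\lambda\in(0,1)\), close to \(1\), such
that \(F_\lambda\) takes a negative value and \(F_\lambda(-a_1)\neq0\). Let \(-a<0\) be
the largest zero of \(F_\lambda\). It is simple, and \(F_1(-a)\neq0\).

By \eqref{eq:criterion},
\[
 \Omega_0=\{x>-a(y_-)^{1/3}\},\qquad y_\pm=\max\{\pm y,0\},
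\]
is an intrinsic Lipschitz domain. The solution \(w_\lambda\) is non-negative in
\(\Omega_0\) and vanishes continuously on its boundary. The solution
\[
 u=x+\frac a{F_1(-a)}\,w_1+w_\lambda
\]
also vanishes continuously there. It equals \(x\) for \(y\geq0\). For \(y<0\),
\[
 u=|y|^{1/3}\Bigl(z+\frac{aF_1(z)}{F_1(-a)}\Bigr)+|y|^{\lambda/3}F_\lambda(z).
\]
The bracket is positive for large \(z\). On any bounded interval \([-a,z_0]\) its
absolute value is at most a multiple of \(F_\lambda\). Since \(\lambda<1\), it follows
that \(u>0\) in \(\Omega_0\cap\{y>-y_0\}\) for some \(y_0>0\).

The quotient \((u+w_\lambda)/u\) equals \(1\) for \(y\geq0\), and tends to \(2\) as
\(y\uparrow0\) with \(x=0\). So it has no limit at any point of \(\{x=y=0\}\).

For general \(m\), use the same domain and functions in the variables
\((x_m,y_m)\). The map \(\pi\) sends \(\{x_m=y_m=0\}\) isometrically onto a space of
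dimension \(4m-2\). This completes the proof of Theorem~\ref{thm:dim}. In the
reflected domain
\[
 \Omega_*=\{x_m>-a((y_m)_+)^{1/3}\}
\]
we have \(n^*\geq2\) on the same set. This completes the proof of
Theorem~\ref{thm:kernel}.

\section{Fatou's theorem}\label{sec:fatou}

When \(\mathsf A\) is smooth, \(\cL\) generates a diffusion \((Z_\tau)\) whose time
coordinate decreases at unit speed. Let \(\zeta\) be its exit time from \(\Omega\).
Under \(\PP_P\), the law of \(Z_\zeta\) is \(\omega^P\).

Let \(O\) and \(U\) be open, with \(U\) bounded, and let \(V\geq0\) be smooth and positive
exactly on \(O\). The probability of entering \(O\) before the exit time \(\zeta_U\) is
the increasing limit of the supersolutions
\(1-\mathbb E_P\exp(-n\int_0^{\zeta_U}V(Z_\tau)\dd\tau)\). Our estimates for
supersolutions therefore apply to it. In particular, the proof of
Lemma~\ref{lem:decay}(i) gives
\begin{equation}\label{eq:kill}
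 \PP_P\bigl(Z\text{ leaves }B_R(P)\text{ before or at time }\zeta\bigr)
 \leq C(\rho(P)/R)^\alpha .
\end{equation}

\subsection{Convergence in backward cones}

The usual proof of the weak type inequality needs a doubling measure. We
replace doubling by the fact that a path is very unlikely to travel far in a thin
layer along the boundary.

\begin{proposition}\label{prop:weaktype}
Let \(f\geq0\) be a bounded Borel function, and let \(P_0\in\Omega\). Then
\[
 \omega^{P_0}(F)\leq Cu_f(P_0),\qquad
 F=\bigl\{\xi:\ u_f(A^-_{2r}(\xi))>1\text{ for some }r<d(P_0,\Delta)\bigr\}.
\]
\end{proposition}

\begin{proof}
Assume first that \(\mathsf A\) is smooth. Put \(\mathcal T=\{u_f\geq c_1\}\). By
\eqref{eq:balls}, we can choose \(c_1\) so that \(\cA_r^-(\xi)\subset\mathcal T\) for
every pair \((\xi,r)\) occurring in the definition of \(F\). Let \(p_0\) be the
probability that the process, started at \(P_0\), hits \(\mathcal T\) before time
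\(\zeta\). Optional stopping gives \(p_0\leq u_f(P_0)/c_1\).

Cover \(\Omega\), with bounded overlap, by closed balls \(Q\) with centers \(P_Q\) and
radii \(c\rho_Q\), where \(\rho_Q=\rho(P_Q)\). For \(j\geq0\), let \(\mathcal W_j\) consist
of those \(Q\) which meet
\[
 D_r(\xi)\cap\{4^{-j-1}r<\rho\leq4^{-j}r\}
\]
for some pair \((\xi,r)\) as above. Let \(H_Q\) be the event that the process hits
\(Q\) before \(\mathcal T\) and before time \(\zeta\).

\emph{Step 1: \(\sum_{Q\in\mathcal W_j}\PP(H_Q)\leq C2^{Cj}p_0\).} Let
\(U_Q=B_{C4^j\rho_Q}(P_Q)\cap\{\rho>c\rho_Q\}\). By the last assertion of
Lemma~\ref{lem:reference}, the process started in \(Q\) hits \(\mathcal T\) before
leaving \(U_Q\) with probability at least \(c4^{-\nu j}\). Hence
\[
 \PP(H_Q)\leq C4^{\nu j}\,
 \PP(\text{the first visit to }\mathcal T\text{ occurs in }U_Q,\text{ before }\zeta).
\]
If \(P\in U_Q\), then \(c4^{-j}\rho(P)\leq\rho_Q\leq C\rho(P)\) and
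\(Q\subset B_{C4^j\rho(P)}(P)\). By volume, \(P\) lies in at most \(C2^{Cj}\) of the sets
\(U_Q\). Summation proves the claim.

\emph{Step 2.} Consider a path which ends at \(\xi\in F\) without hitting
\(\mathcal T\), and let \(r\) be a corresponding radius. Put
\(\theta_\tau=(1-d(Z_\tau,\xi)/r)^+\). The inequality
\(\rho(Z_\tau)\geq\theta_\tau^2r\) holds at time \(0\) and fails near time \(\zeta\). At
the last time \(\tau_*\) when it holds, it is an equality. Choose \(j\) with
\(2^{-j-1}<\theta_{\tau_*}\leq2^{-j}\). Then \(Z_{\tau_*}\) lies in some
\(Q\in\mathcal W_j\), and \(H_Q\) occurs. If \(j\geq2\), follow the path from time
\(\tau_*\) until \(\theta\) has doubled. It stays in
\(\{0<\rho\leq4\rho(Z_{\tau_*})\}\), and moves a distance at least
\(\theta_{\tau_*}r\geq2^j\rho(Z_{\tau_*})\).

Given \(H_Q\), the probability of such a passage starting from \(Q\) is at most
\(C\exp(-c2^j)\). To see this, use \eqref{eq:kill} to find a concentric ball \(Q'\), of
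radius \(C\rho_Q\), such that the process started in \(Q\) is killed in \(Q'\) with
probability at least \(1/2\). The expected number of crossings from \(Q\) to
\(\partial Q'\) is then at most one. For large \(j\), after one of these crossings the
path must move a distance \(c2^j\rho_Q\) within \(\{0<\rho\leq C\rho_Q\}\). By repeated
use of \eqref{eq:kill}, this has probability at most \(C\exp(-c2^j)\).

The two steps give
\[
 \omega^{P_0}(F)\leq p_0+\sum_{j\geq0}C2^{Cj}e^{-c2^j}p_0\leq Cu_f(P_0).
\]

For general \(\mathsf A\) and continuous \(f\), use the approximations of
Section~\ref{sub:dirichlet}. The set \(F\) is open in \(\Delta\), each of its compact
subsets lies in the corresponding set for \(\mathsf A_j\) when \(j\) is large, and
\(\omega_j^{P_0}\to\omega^{P_0}\) weakly. So the inequality persists. It extends to
lower semicontinuous \(f\) by monotone convergence. Finally, a bounded Borel
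function has bounded lower semicontinuous majorants with nearly the same integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fatou}]
Let \(\varphi\) be bounded and continuous. By \eqref{eq:balls},
\[
 \limsup_{\Gamma^-(\xi)\ni P\to\xi}|u_f(P)-f(\xi)|
 \leq C\limsup_{r\to0}u_{|f-\varphi|}(A_r^-(\xi))+|f-\varphi|(\xi).
\]
By Proposition~\ref{prop:weaktype}, the right side exceeds \(\varepsilon\) on a set of
\(\omega^{P_0}\)-measure at most
\(C\varepsilon^{-1}\|f-\varphi\|_{L^1(\omega^{P_0})}\). This can be made arbitrarily
small.
\end{proof}

\subsection{A one-way barrier}

It suffices to prove Theorem~\ref{thm:nofatou} for \(m=1\). Indeed, the components
\((x_m,y_m,t)\) of the diffusion form the diffusion for \(m=1\), so the domain and
the data can be extended independently of \((x',y')\). From now on \(m=1\) and
\(\cL=\cK\), and \(a,\lambda,\Omega_*\) are as in Section~\ref{sec:example}.

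A path in \(\overline{\Omega_*}\) cannot pass from \(y\geq0\) to \(y<0\), because
\(\dot y=x\geq0\) wherever \(y\leq0\). This makes the two sides of the origin very
unequal in measure. Put \(I_r=B_{r/2}((0,-r^3,0))\), and note that
\(\overline{I_r}\subset\{y<0\}\).

\begin{lemma}\label{lem:gadget}
Let \(M\) be at least the Lipschitz constant of \(\Omega_*\). There is \(R\geq2\), and
for each \(r\in(0,1/4)\) there is \(\varepsilon_r\in(0,r)\), such that the following
holds. Suppose that \(\Omega\) has constant \(M\), and that
\[
 |\psi(y,t)+a(y_+)^{1/3}|\leq\varepsilon_r\qquad\text{for }|y|\leq2R^3,\ |t|\leq2R^2 .
\]
Then, with constants independent of \(r\):
\begin{enumerate}
\item[(a)] there is \(P^*\in B_2\) with \(\rho(P^*)\geq c\) and
\(\omega^{P^*}(B_{Cr})\geq cr^{4+\lambda}\);
\item[(b)] the process started on \(\Omega\cap\partial B_1\) is killed before leaving
\(B_R\) with probability at least \(1/2\), and is killed in \(I_r\) before leaving
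\(B_R\) with probability at most \(Cr^5\);
\item[(c)] there is \(P_r\in I_r\) with \(\rho(P_r)\geq cr\) and
\(\omega^{P_r}(I_r)\geq7/8\).
\end{enumerate}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:kill} gives the first part of (b) for large \(R\). It also gives
(c), with \(P_r=(cr,-r^3,0)\) and \(c\) small.

\emph{Proof of (a).} Fix a non-zero
\(f\in C_c^\infty(\Omega_*\cap B_1\cap\{y>0\})\) with \(0\leq f\leq1\), and put
\(f_r=r^{-2}f(\delta_{1/r}\cdot)\). Let \(w(P)\) be the expected integral of
\(f_r(Z_\tau)\) up to the exit time from \(\Omega_*\cap B_2\). Then \(\cK w=-f_r\), and
\(w\) vanishes continuously on \(\partial\Omega_*\cap B_2\). The function
\(g=w_\lambda(x,-y)\) solves \(\cK^*g=0\) in \(\Omega_*\) and vanishes on the boundary. It
is homogeneous of degree \(\lambda\), and positive for \(y>0\). Take
\(\chi\in C_c^\infty(B_{3/4})\) equal to one on \(B_{2/3}\). By Lemma~\ref{lem:green} and
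the Caccioppoli inequality,
\[
 cr^{4+\lambda}=\int f_rg=\cB_\chi(w,g)\leq C\sup_{B_1\setminus B_{1/2}}w .
\]
By \eqref{eq:carleson} at scale \(1/(8K)\), we have \(w(P^*)\geq cr^{4+\lambda}\) at some
\(P^*\in B_2\) of height at least \(c\).

A path spends time at most \(2r^2\) in \(B_r\). So the process started at \(P^*\) enters
\(B_r\) before leaving \(\Omega_*\cap B_2\) with probability at least
\(cr^{4+\lambda}\). Each such piece of path has positive distance from
\(\partial\Omega_*\). Hence the same bound, with \(c/2\), holds in \(\Omega\) if
\(\varepsilon_r\) is small. Now (a) follows from \eqref{eq:kill}.

\emph{Proof of the second part of (b).} Let \(h(P)\) be the Kolmogorov measure of
\(\overline{I_r}\) for the half-space \(\{x>0\}\), extended by zero. Translation
invariance in \((y,t)\) gives \(\iint h(x,y,t)\dd y\dd t\leq Cr^5\) for every \(x>0\). By
\eqref{eq:carleson}, \eqref{eq:power} and \eqref{eq:balls} in the half-space,
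\[
 \sup_{\partial B_1}h\leq C\inf_{\cA_2^+(0)}h\leq Cr^5 .
\]
Consider domains \(\Omega_n\) which satisfy the hypothesis with errors tending to
zero, and starting points \(P_n\to P\in\partial B_1\). Realize the processes as left
translates of one process. If the event in question occurs for infinitely many
\(n\), then the path from \(P\) stays in \(\overline{\Omega_*}\) until it reaches a point
of \(\partial\Omega_*\cap\overline{I_r}\). It then lies in \(\{y<0,\ x\geq0\}\) throughout.
Brownian motion becomes negative immediately after hitting zero, so this has
probability at most \(h(P)\). By Fatou's lemma, the upper limit of the
probabilities is at most \(Cr^5\). The assertion follows for small \(\varepsilon_r\).
\end{proof}

\subsection{Construction of the domain}

Take \(\chi\in C_c^\infty((-3,3)^2)\) equal to one on \([-2,2]^2\), and a smooth
\(\vartheta:\R\to[0,1]\) which is zero on \((-\infty,1]\) and one on \([2,\infty)\). For
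\(0<\theta<1\) put
\[
 \Phi_\theta(y,t)=-a\chi(y,t)\,\vartheta(y/\theta)\,(y_+)^{1/3}.
\]
These smooth functions satisfy \eqref{eq:criterion} uniformly. Let
\(M_0\geq2\sup_\theta\|\Phi_\theta\|_\infty\) be a common Lipschitz constant for them
and for \(\Omega_*\), and put \(M=M_0+1\). Fix \(L\geq4\) so large that every sum of
translates of \(\Phi_\theta\), with \((L/2)\)-separated centers \((0,y,t)\), also has
constant \(M_0\). This is possible because in \eqref{eq:lip} only pairs with
\([P]\leq1\) need to be checked, and such a pair meets at most one of the supports.

\begin{lemma}\label{lem:insert}
Let \(\psi\) be smooth and bounded, with bounded gradient and intrinsic Lipschitz
constant \(M'<M\). Fix \(\theta\). Let \(\cN\) be a maximal \(Ls\)-separated subset of
the graph of \(\psi\), and put
\[
 \widetilde\psi(y,t)=\psi(y,t)+s\sum_{\xi\in\cN}\Phi_\theta
 \Bigl(\frac{y-y_\xi+(t-t_\xi)x_\xi}{s^3},\frac{t-t_\xi}{s^2}\Bigr).
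\]
For small \(s\), the function \(\widetilde\psi\) is smooth and bounded, with bounded
gradient and constant less than \(M\), and \(|\widetilde\psi-\psi|\leq Cs\). In the
coordinates \(\xi\circ\delta_s(\cdot)\), its graph converges on \([-2,2]^2\) to that of
\(\Phi_\theta\) as \(s\to0\), uniformly in \(\xi\in\cN\).
\end{lemma}

\begin{proof}
Translate any point of the graph of \(\psi\) to the origin, and dilate by \(1/s\). Then
\(\psi(0)=0\) and \(\nabla\psi=O(s)\), and the term with center \((x_1,y_1,t_1)\) becomes
\(\Phi_\theta(y-y_1+(t-t_1)x_1,t-t_1)\). On a bounded set only centers in a bounded set
contribute, by \eqref{eq:lip}, and they have \(x_1=O(s)\). So on bounded sets
\(\widetilde\psi\) differs by \(o(1)\) in \(C^1\) from a sum of translates of
\(\Phi_\theta\) with \((L/2)\)-separated centers. This holds uniformly in the chosen
point. It proves everything except the bound on the Lipschitz constant.

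For that, we compare \(|\widetilde\psi(y,t)-\widetilde\psi(0)|\) with
\(D=|y+t\widetilde\psi(0)|^{1/3}+|t|^{1/2}\). If \(D\leq\varepsilon\), their ratio is at
most \(C_\theta\varepsilon\), because \(|y|+|t|\leq CD^2\). If \(D\geq1/\varepsilon\), then
\[
 |\widetilde\psi(y,t)-\widetilde\psi(0)|\leq|\psi(y,t)|+C\leq M'(D+CD^{2/3})+C,
\]
and the ratio is at most \(M'+C\varepsilon^{1/3}\). In the remaining range it is at
most \(M_0+o(1)\) as \(s\to0\). Choose \(\varepsilon\) first and \(s\) afterwards.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nofatou}]
Put \(r_j=r_*j^{-1/(4+\lambda)}\) for \(j\geq1\), where \(r_*\) is small. Since
\(\lambda<1\),
\[
 \sum_jr_j^5\leq Cr_*^5,\qquad
 \sum_{j\text{ even}}r_j^{4+\lambda}=\sum_{j\text{ odd}}r_j^{4+\lambda}=\infty .
\]
Start with \(\psi_0=0\). Obtain \(\psi_j\) from \(\psi_{j-1}\) by Lemma~\ref{lem:insert},
with a small parameter \(\theta_j\) and scale \(Rs_j\), and let \(\cN_j\) be the set of
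centers. If \(s_j\) decreases fast enough, \(\psi_j\) converges uniformly to a function
\(\psi\) with constant \(M\). Moreover, for every \(\xi\in\cN_j\), the limiting domain
\(\Omega\) satisfies the hypothesis of Lemma~\ref{lem:gadget} with \(r=r_j\), in the
coordinates \(\xi\circ\delta_{s_j}(\cdot)\). We may also take \(s_{j+1}/(r_js_j)\) as
small as we wish. The balls \(B_{Rs_j}(\xi)\), \(\xi\in\cN_j\), are disjoint, and every
point of \(\Delta\) is within \(Cs_j\) of \(\cN_j\). Put
\[
 \mathbf I_j=\bigcup_{\xi\in\cN_j}\xi\circ\delta_{s_j}I_{r_j},\qquad
 \mathbf S_j=\bigcup_{\xi\in\cN_j}B_{Cr_js_j}(\xi),
\]
with \(C\) as in part (a) of Lemma~\ref{lem:gadget}.

\emph{Step 1: \(\omega^P(\mathbf I_j)\leq Cr_j^5\) if \(\rho(P)\geq Cs_j\).} Start a trial
when the process hits a sphere \(\partial B_{s_j}(\xi)\), \(\xi\in\cN_j\), and end it when
the process leaves \(B_{Rs_j}(\xi)\) or is killed. It can be killed in \(\mathbf I_j\)
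only during a trial. By part (b), each trial does so with probability at most
\(Cr_j^5\), and the expected number of trials is at most two.

\emph{Step 2: for a large constant \(L_1\), we have
\(\omega^P(\mathbf S_j)\geq cr_j^{4+\lambda}\) if \(\rho(P)=L_1s_j\).} Write
\(u=\omega^{(\cdot)}(\mathbf S_j)\) and \(s=L_1s_j\), and let \(\xi_1\in\Delta\) be the point
below \(P\). Take the point \(\xi_2\in\Delta\) of the form
\(\xi_1\circ(x,\ell^3s^3,-K_1s^2)\), where \(\ell\) is a large structural constant. By
Lemma~\ref{lem:fast} and \eqref{eq:power},
\[
 u(A_s^+(\xi_2))\leq Cu(A_s^-(\xi_1))\leq Cu(P).
\]
Some center is within \(Cs_j\) of \(\xi_2\). For large \(L_1\), its point \(P^*\) from part
(a) lies in \(D_{2s}(\xi_2)\). By \eqref{eq:power},
\(cr_j^{4+\lambda}\leq u(P^*)\leq Cu(A_s^+(\xi_2))\).

\emph{Step 3.} Start the process at any point of \(\Omega\). For large \(j\), let
\(\tau_j\) be the first time when \(\rho=L_1s_j\). By \eqref{eq:kill} and the choice of
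\(s_{j+1}\), the event \(d(Z_{\tau_{j+1}},Z_\zeta)\geq r_js_j\) has conditional probability
at most \(2^{-j}\), given the past up to time \(\tau_j\). By Step 2, the event
\[
 d(Z_{\tau_{j+1}},\mathbf S_j)<r_js_j,
\]
which is determined at time \(\tau_{j+1}\), has conditional probability at least
\(cr_j^{4+\lambda}-2^{-j}\). By L\'evy's conditional Borel--Cantelli lemma, it occurs
almost surely for infinitely many \(j\) of each parity. With the ordinary
Borel--Cantelli lemma, we conclude that almost every \(\xi'\in\Delta\) satisfies
\begin{equation}\label{eq:io}
 d(\xi',\cN_j)\leq Cr_js_j
\end{equation}
for infinitely many even and infinitely many odd \(j\).

\emph{Step 4.} Define \(f=(-1)^j\) on
\(\mathbf I_j\setminus\bigcup_{i>j}\mathbf I_i\) for each \(j\), and \(f=0\) elsewhere. Let
\(\xi\in\cN_j\), and let \(P\) be the corresponding point from part (c). Then
\(\omega^P(\mathbf I_j)\geq7/8\). Since \(\rho(P)\geq cr_js_j\), Step 1 gives
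\(\sum_{i>j}\omega^P(\mathbf I_i)\leq Cr_*^5\leq1/8\). Hence \(f=(-1)^j\) on a set of
\(\omega^P\)-measure at least \(3/4\), and
\[
 (-1)^ju_f(P)\geq\tfrac12 .
\]
If \(d(\xi',\xi)\leq Cr_js_j\), then \(d(P,\xi')\leq Cr_js_j\), and \(P\in\Gamma_b(\xi')\) for
a fixed \(b\). The theorem now follows from \eqref{eq:io}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The hypotheses on the variable \(y_m\) in \cite{NP,LN,N} ensure that \(\Sigma\) is
empty. Section~\ref{sec:example} shows that some hypothesis is needed for this.
Without one, \(\Sigma\) still has codimension at least three in the boundary, the
weight of \(y_m\). Theorem~\ref{thm:nofatou} shows that the absence of uniform
estimates also has an effect at almost every boundary point.

Two questions are left open. We do not know whether the set \(\{n\geq2\}\) always
has \(\sigma\)-finite \((4m-2)\)-dimensional measure, or whether it is covered by
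countably many intrinsic Lipschitz graphs in the direction \(y_m\). Also, the proof
of Lemma~\ref{lem:fast} uses that \(y\) is the only transported block of variables.
For Kolmogorov operators with longer chains of integrations, the sharp size of
\(\Sigma\) remains to be determined.

\end{document}
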